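\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arsinh}{arsinh}

\title[Fenchel-Nielsen coordinates without length bounds]{Fenchel-Nielsen coordinates and the Teichm\"uller metric for arbitrary pair of pants decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Alessandrini, Liu, Papadopoulos, Su and Sun showed that Fenchel-Nielsen coordinates give a locally bi-Lipschitz model of the quasiconformal Teichm\"uller space of a surface of infinite type, provided that the curves of the pair of pants decomposition have bounded lengths. We treat arbitrary decompositions. We define an explicit distance on the set of all Fenchel-Nielsen coordinates, and we prove that it is globally bi-Lipschitz equivalent to the Teichm\"uller distance, with an absolute constant. Nothing is assumed about the lengths, the twists, the topology or the completeness of the surfaces. In particular, we obtain a necessary and sufficient condition on the coordinates for two marked surfaces to be quasiconformally equivalent. We also show that, for complete surfaces without boundary, the usual sup-norm condition is the correct one only when the lengths are bounded.
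\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a connected oriented surface, of finite or infinite type, with a pair of pants decomposition $\PP=\{\gamma_i\}$. Punctures and compact boundary components are allowed. By a \emph{hyperbolic structure} we mean a marked structure obtained by gluing hyperbolic pairs of pants along $\PP$. These are the Nielsen-convex structures of \cite[Theorem 4.5]{ALPSS}, and they need not be complete. They are parametrized by their lengths $l_i>0$ and their twists $t_i\in\mathbb{R}$, which we measure in arclength. Boundary curves have no twist.

We write $d_{qc}(X,Y)\in[0,\infty]$ for the infimum of $\frac12\log K(f)$ over the quasiconformal maps $f:X\to Y$ that respect the markings up to homotopy. We also write
\[
d_{FN}(X,Y)=\sup_i\max\left(\left|\log\frac{l_i(X)}{l_i(Y)}\right|,\ |t_i(X)-t_i(Y)|\right).
\]
The structures at finite distance from a basepoint $H_0$ form the spaces $\TT_{qc}(H_0)$ and $\TT_{FN}(H_0)$ respectively. Whenever $\TT_{FN}(H_0)$ is mentioned, the twists of $H_0$ are normalized by $0\le t_i<l_i$.

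Alessandrini, Liu, Papadopoulos, Su and Sun \cite[Theorem 8.10]{ALPSS} proved that if $H_0$ is complete and \emph{upper-bounded}, that is, $\sup_i l_i(H_0)<\infty$, then these two spaces coincide and their metrics are locally bi-Lipschitz equivalent. The equivalence is not global \cite{ALPS}. Without the upper bound, long curves bunch together, and \v Sari\'c and Whitney \cite[\S1]{SW} record that the coordinates of the points of $\TT_{qc}(H_0)$ are not known.

We remove both the upper bound and the restriction to a local comparison, by replacing $d_{FN}$ with another explicit distance $d_\PP$. Cut each pair of pants into two ideal triangles, and lift the resulting lamination to the universal cover. Each triangle $T$ lying between two leaves $g$ and $k$ points either up or down, and it has a height $\sigma(T)$. Differences of heights are integer combinations of the half-lengths and of the twists, the latter being shifted by an explicit function of the lengths. Put
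\[
A=\sum_{T\text{ up}}e^{\sigma(T)},\qquad B=\sum_{T\text{ down}}e^{-\sigma(T)}.
\]
Stop these sums when their product reaches $1$. The resulting values of $\log A$ and $-\log B$ are called the \emph{levels} of the two ends of $k$. A further number $n(g,k)$ counts how many times the product reaches $1$ on the way from $g$ to $k$. The distance $d_\PP$ is the largest change in the quantities
\[
\arsinh(\text{difference of two levels})\qquad\text{and}\qquad\log(1+n).
\]
The precise statement, including the treatment of the boundary, is Definition \ref{def:dP}. Our main result is the following.

\medskip
\noindent{\bf Theorem \ref{th:main}.} {\it There is an absolute constant $C$ such that for every surface $S$, every pair of pants decomposition $\PP$ and all hyperbolic structures $X$ and $Y$,
\[
C^{-1}d_\PP(X,Y)\le d_{qc}(X,Y)\le C\,d_\PP(X,Y).
\]
In particular, $X\in\TT_{qc}(H_0)$ if and only if $d_\PP(H_0,X)<\infty$.}
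\medskip

The next result shows that $d_{FN}$ has to be replaced as soon as the lengths are unbounded. The implication $(1)\Rightarrow(2)$ is the theorem of \cite{ALPSS}.

\medskip
\noindent{\bf Theorem \ref{th:converse}.} {\it Suppose that $S$ has no boundary and that $H_0$ is complete. The following are equivalent:
\begin{enumerate}
\item $H_0$ is upper-bounded;
\item $\TT_{qc}(H_0)=\TT_{FN}(H_0)$;
\item adding $1$ to every twist of $H_0$ gives a point of $\TT_{qc}(H_0)$.
\end{enumerate}
}
\medskip

Unlike $d_{FN}$, the distance $d_\PP$ does not identify $\TT_{qc}(H_0)$ with a linear space, and it involves arbitrarily many coordinates at a time. Example \ref{ex:signs} shows that no condition on the absolute values of the changes in the individual coordinates could describe $\TT_{qc}(H_0)$ in general.

Earlier work on these coordinates, such as \cite{Shiga,Sa2,Sa3}, concerns bounded or upper-bounded decompositions. Basmajian and \v Sari\'c \cite{BS} studied the length spectrum closure of $\TT_{qc}$ for flutes with rapidly increasing lengths. The closest predecessor of our criterion is \v Sari\'c's characterization of quasisymmetric maps by sums of exponentials of shears along the fans of the Farey tessellation \cite{Sa1}; see also \cite{PS}, and \cite{SW} for surfaces with a bounded ideal triangulation. Theorem \ref{th:general} below gives such a characterization for every maximal lamination with countably many leaves. In finite type, the formulae of Minsky \cite{Mi} and Rafi \cite{Ra} estimate $d_{qc}$ with additive errors that depend on the topology. Theorem \ref{th:main} has no such error.

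The proof borrows three ideas. Heights are the shear coordinates of Thurston \cite{Th1} and Bonahon \cite{Bo}. Stopping at $AB=1$ imitates the classical two-sided estimate for the Weyl function of a Krein string, due to Kac and Kasahara (see \cite{Ka}). At large distances we use the complex earthquakes of McMullen \cite{Mc}, in the form given by Epstein, Marden and Markovic \cite{EMM}.

The paper is organized as follows. Sections \ref{s:hyp} and \ref{s:qc} contain preliminaries on chains of ideal triangles and on quasiconformal mappings. Section \ref{s:FN} defines $d_\PP$. Section \ref{s:est} compares levels with cross-ratios, and Section \ref{s:main} deduces the main theorem. Section \ref{s:upper} concerns the upper-bound condition, and Section \ref{s:ex} contains examples. The letter $C$ denotes positive absolute constants, which may change from line to line.

\section{Preliminaries on hyperbolic geometry}\label{s:hyp}

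A \emph{triangulation} of $\HH$ will mean a geodesic lamination $\lambda$ with countably many leaves whose complementary regions are ideal triangles. It need not be locally finite. The endpoints of the leaves are its \emph{vertices}. Every point of $\HH$ is within distance $1$ of $\lambda$, so the vertices are dense in $\partial\HH$.

Fix an oriented leaf $g$ and an origin on it. In \emph{coordinates adapted to $g$}, the leaf runs from $0$ to $\infty$ in the upper half-plane and the origin is $\ii$. The point $\ii e^y$ has \emph{height} $y$. For another leaf $k$, let $[g,k]$ consist of $g$, $k$ and the leaves separating them. This set is countable, compact and totally ordered. We describe the case where $k$ is on the right of $g$; the other case reduces to it by $z\mapsto-\bar z$.

A leaf $m\in[g,k]$ has a \emph{lower} endpoint $a$ and an \emph{upper} endpoint $1/c$, where $a,c\ge0$ and
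\begin{equation}\label{eq:ac}
ac=\tanh^2\bigl(\tfrac12\dist(g,m)\bigr).
\end{equation}
Two consecutive leaves are sides of a triangle. It points \emph{up} if they share their upper endpoint, and \emph{down} otherwise. Join the corresponding points $(a,c)$ by a segment, which is horizontal in the first case and vertical in the second. This gives a monotone path $\Pi=\Pi(g,k)$ starting at $(0,0)$. All but countably many of its points are interior to segments.

The horocycles centred at the common vertex identify two consecutive leaves isometrically. There is a unique continuous family of isometries $g\to m$, for $m\in[g,k]$, which starts with the identity and respects these identifications. We call it the \emph{transport}. Its existence is shown in Lemma \ref{lem:matrix}. It is unique because two such families differ by translations, whose length extends to a continuous function on $\Pi$ with countable range.

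The \emph{height} $\sigma(T)$ of a triangle $T$ is the height of the point where its inscribed circle touches the side facing $g$, transported to $g$. Summing over the triangles between $g$ and $k$, we put
\[
A(g,k)=\sum_{T\text{ up}}e^{\sigma(T)},\qquad B(g,k)=\sum_{T\text{ down}}e^{-\sigma(T)},\qquad \omega(g,k)=A(g,k)B(g,k).
\]
If all leaves of $[g,k]$ are given the transported orientation and origin, then $A$ and $B$ are additive and are symmetric in $g$ and $k$. Reversing $g$ exchanges $A$ and $B$, and $\omega$ depends on no choice. We regard $A$ and $B$ as continuous functions on $\Pi$, each term being added gradually along its segment.

\begin{lemma}\label{lem:matrix}
Along $\Pi$, put
\[
s=\exp\int\frac{c\,da}{1-ac},\qquad p=\exp\int\frac{a\,dc}{1-ac},\qquad
M=\begin{pmatrix}p&q\\ r&s\end{pmatrix}=\begin{pmatrix}p&as\\ cp&s\end{pmatrix}.
\]
At each leaf, $M$ is the transport from $g$. Moreover
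\begin{equation}\label{eq:ode}
dA=s^2da,\qquad dB=p^2dc,\qquad dM=M\,dW,\quad\text{where }W=\begin{pmatrix}0&A\\B&0\end{pmatrix}.
\end{equation}
We have $p,s\ge1$, $q\ge A$, $r\ge B$, and
\begin{equation}\label{eq:ineq}
1+AB\le ps=\frac1{1-ac}\le e^{AB},\qquad a\le A\le ae^{AB},\qquad c\le B\le ce^{AB}.
\end{equation}
\end{lemma}

\begin{proof}
Adding the two integrals gives $ps=1/(1-ac)$, so $\det M=1$. The map $M$ sends $(0,\infty)$ to $(a,1/c)$, and differentiation gives
\[
M^{-1}dM=\begin{pmatrix}0&s^2da\\p^2dc&0\end{pmatrix}.
\]
Across a triangle pointing up, $M$ is therefore multiplied on the right by $z\mapsto z+\alpha$, where $\alpha=\int s^2da$. This is the horocyclic identification. The triangle is the image under $M$ of $(0,\alpha,\infty)$, so its height is $\log\alpha$. Triangles pointing down are symmetric. This proves the first assertion and \eqref{eq:ode}.

From $dq=p\,dA$ and $dr=s\,dB$ we get $A\le q\le pA$ and $B\le r\le sB$. Hence $ps=1+qr\ge1+AB$ and
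\[
d\log(ps)=\frac qp\,dB+\frac rs\,dA\le d(AB).
\]
Finally $a\le A\le q=as\le ae^{AB}$, and likewise for $B$.
\end{proof}

Let $(A^*,B^*)$ be the value of $(A,B)$ at the point of $\Pi$ where $AB=1$, or at the end of $\Pi$ if $\omega(g,k)\le1$. Equivalently,
\begin{equation}\label{eq:max}
A^*=\max_\Pi\min(A,1/B),\qquad B^*=\max_\Pi\min(B,1/A).
\end{equation}

\begin{definition}
An \emph{end} seen from $g$ is a pair $\xi=(k,v)$, where $v$ is an endpoint of the leaf $k$ but not of $g$. Its \emph{level} $\rho_g(\xi)$ is $\log A^*$ if $v$ is the lower endpoint of $k$, and $-\log B^*$ if $v$ is the upper endpoint.
\end{definition}

A difference of two levels does not depend on the origin. It changes sign when $g$ is reversed.

\begin{lemma}\label{lem:level}
The error $\eta_g(\xi)=\log|v|-\rho_g(\xi)$ satisfies $|\eta_g(\xi)|\le1$.
\end{lemma}

\begin{proof}
If $\omega\le1$, this follows from \eqref{eq:ineq}. Otherwise let $(a_*,c_*)$ be the point of $\Pi$ where $AB=1$. Then $A^*/e\le a_*\le|v|\le1/c_*\le e/B^*$, and $A^*=1/B^*$.
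\end{proof}

A \emph{subdivision} of $[g,k]$ into $N$ pieces is an increasing sequence of leaves $g=g_0,\dots,g_N=k$. Taking the supremum over all subdivisions, we put
\[
n(g,k)=\sup\sum_{j=1}^N\min\bigl(1,\omega(g_{j-1},g_j)\bigr).
\]

\begin{lemma}\label{lem:n}
Let $n=n(g,k)$.
\begin{enumerate}
\item We have $n\le\dist(g,k)$.
\item The supremum may be restricted to subdivisions with $N\le2n+1$.
\item There is a subdivision with $N\le2n+1$ and $\omega(g_{j-1},g_j)\le1$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:ac} and \eqref{eq:ineq}, two leaves at distance $d$ satisfy $\omega\le\sinh^2(d/2)$, so $\min(1,\omega)\le d$. Distances between nested geodesics are superadditive, and (1) follows.

If $\omega(g_{j-1},g_{j+1})>1$ for all $j$, then keeping every second leaf shows that $\lfloor N/2\rfloor\le n$. If instead $\omega(g_{j-1},g_{j+1})\le1$ for some $j$, then deleting $g_j$ does not decrease the sum, since $\omega$ is superadditive. This proves (2). For (3), take for $g_{j+1}$ the last leaf of $[g_j,k]$ with $\omega(g_j,g_{j+1})\le1$.
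\end{proof}

We denote by $\pi_g$ the orthogonal projection to $g$. For $a\le x\le1/c$ we have
\begin{equation}\label{eq:sinh}
\sinh\dist\bigl(\ii x,(a,1/c)\bigr)=\frac{a/x+cx}{1-ac}\le\frac{1+ac}{1-ac}.
\end{equation}

\begin{lemma}\label{lem:proj}
If $k$ separates the ideal point $x$ from $g$, then
\[
\dist(\pi_gx,\pi_g\pi_kx)\le\pi/2\qquad\text{and}\qquad\sinh\dist(\pi_gx,k)\le\cosh\dist(g,k).
\]
\end{lemma}

\begin{proof}
At time $t$, the ray from $\pi_kx$ to $x$ is at distance at least $t$ from $g$. Its projection therefore has length at most $\int_0^\infty dt/\cosh t=\pi/2$. The second inequality is \eqref{eq:sinh}.
\end{proof}

\section{Quasiconformal mappings and cross-ratios}\label{s:qc}

All homeomorphisms of $\partial\HH$ preserve the orientation. An \emph{ideal square} is a quadruple with cross-ratio $-1$. The norm $\|h\|_{cr}$ of a homeomorphism $h$ is the supremum of $\bigl|\log|\mathrm{cr}(hq)|\bigr|$ over all ideal squares $q$. It is finite exactly when $h$ is quasisymmetric. If $h$ conjugates a Fuchsian group $\Gamma$ to a Fuchsian group, we let $K_\Gamma(h)\in[1,\infty]$ be the least dilatation of a $\Gamma$-equivariant extension of $h$ to $\HH$. We write $\psi=\arsinh$.

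\begin{lemma}\label{lem:teich}
If $h$ fixes $0$ and $\infty$ and has a $K$-quasiconformal extension, then
\[
\bigl|\psi(\log|h(x)/h(y)|)-\psi(\log|x/y|)\bigr|\le C\log K\qquad(x,y\in\mathbb{R}\setminus\{0\}).
\]
\end{lemma}

\begin{proof}
By Teichm\"uller's theorem \cite[Chapter III]{Ah}, a $K$-quasiconformal map of the sphere fixing $0,1,\infty$ moves each point by at most $\log K$ in the hyperbolic metric of $\mathbb{C}\setminus\{0,1\}$. This metric has density at least $1/\bigl(|z|(C+|\log|z||)\bigr)$ \cite{He}, so $\psi(\log|z|)$ is a Lipschitz function for it. Extend $h$ to the sphere by reflection, and apply this to $z\mapsto h(yz)/h(y)$.
\end{proof}

We shall use three further results.

\begin{theorem}[Bonsante--Schlenker \cite{BoS}, Seppi \cite{Se}]\label{th:seppi}
Every quasisymmetric $h$ has a unique quasiconformal minimal Lagrangian extension, and its dilatation satisfies $\log K\le C\|h\|_{cr}$.
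\end{theorem}

By uniqueness, this extension is natural under all isometries of $\HH$.

The norm $\|\mu\|$ of a measured lamination on $\HH$ is the supremum of the measures of transverse geodesic arcs of length $1$.

\begin{theorem}[Thurston \cite{Th2}, Gardiner--Hu--Lakic \cite{GHL}]\label{th:quake}
Every homeomorphism $h$ of $\partial\HH$ is the boundary map of a left earthquake $\mathcal E_\mu$, for a unique measured lamination $\mu$, and $\|\mu\|\le C\|h\|_{cr}$. The same holds for right earthquakes.
\end{theorem}

\begin{theorem}[Epstein--Marden--Markovic {\cite[\S6]{EMM}}; see also \cite{BCY}]\label{th:emm}
There is a domain $U\subset\mathbb{C}$ containing the closed upper half-plane with the following property. For every $\mu$ with $\|\mu\|=1$, the earthquake path $t\mapsto[\mathcal E_{t\mu}|_{\partial\HH}]$, $t\in\mathbb{R}$, extends to a holomorphic map from $U$ to the universal Teichm\"uller space.
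\end{theorem}

Which of the two half-planes occurs here is a matter of convention and plays no role below. The next proposition improves the bound of Theorem \ref{th:seppi} from linear to logarithmic, when $h^{-1}$ is also controlled.

\begin{proposition}\label{prop:ext}
Let $h$ conjugate $\Gamma$ to a Fuchsian group, and suppose that $R=\max(\|h\|_{cr},\|h^{-1}\|_{cr})$ is finite. Then $\log K_\Gamma(h)\le C\log(1+R)$.
\end{proposition}

\begin{proof}
By Theorem \ref{th:seppi}, we may assume that $R\ge2$. Let $\mu$ be the left earthquake measure of $h$. It is $\Gamma$-invariant by uniqueness. Its image $\mu'$ under $\mathcal E_\mu$ is the right earthquake measure of $h^{-1}$. So both $\mu$ and $\mu'$ have norm at most $CR$.

Let $\Phi$ and $\Phi'$ be the holomorphic extensions of the earthquake paths of $\mu$ and $\mu'$. After rescaling in Theorem \ref{th:emm}, they are defined near the closed upper half-plane and on a disc $|t|<2\varepsilon$, where $\varepsilon=1/(CR)$. The identity $\Phi(1+t)=\Phi'(t)\circ h$ holds for $t\ge0$, hence on the upper half-plane.

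Holomorphic maps from a disc to Teichm\"uller space are Lipschitz from the hyperbolic metric to the Teichm\"uller metric \cite{Ga}. Applying this to the disc $|t|<2\varepsilon$, we see that $\Phi(\ii\varepsilon)$ is within distance $C$ of $\Phi(0)=[\mathrm{id}]$. In the same way, $\Phi(1+\ii\varepsilon)$ is within distance $C$ of $\Phi(1)=[h]$. The points $\ii\varepsilon$ and $1+\ii\varepsilon$ are at hyperbolic distance at most $C\log R$ in the upper half-plane. Hence the image of $\Phi$ contains a sequence $\mathrm{id}=h_0,\dots,h_N=h$, with $N\le C\log R$, whose consecutive terms are at distance at most $C$. By Lemma \ref{lem:teich}, $\|h_{j+1}h_j^{-1}\|_{cr}\le C$.

The classes that conjugate $\Gamma$ to a Fuchsian group are the common fixed points of the holomorphic maps $[f]\mapsto[f\circ\gamma]$, $\gamma\in\Gamma$. They include $\Phi(\mathbb{R})$, so by the identity theorem they include every $h_j$. Now extend each $h_{j+1}h_j^{-1}$ by Theorem \ref{th:seppi} and compose the extensions.
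\end{proof}

\section{Fenchel-Nielsen coordinates and the distance $d_\PP$}\label{s:FN}

Orient the boundary of each pair of pants so that the pair of pants lies on the right. Spin its three seams around the boundary curves in this direction; a seam going to a puncture runs into the cusp. The resulting geodesics cut the pair of pants into two ideal triangles.

The metric completion of a structure $X$ has geodesic boundary, consisting of $\partial S$ and possibly of some open geodesics \cite[\S4]{ALPSS}. Let $X^d$ be its double along the whole boundary, or $X$ itself if this boundary is empty. Then $X^d$ is complete and has no boundary. Take the curves $\gamma_i$, the spun seams and the boundary geodesics, together with their mirror images. They lift to a triangulation $\lambda_X$ of $\HH$. We call the lifts of the boundary geodesics \emph{mirrors}.

The \emph{shear} of two triangles $T,T'$ is $\sigma(T')-\sigma(T)$, computed from a separating leaf that has $T'$ on its right. It is symmetric, and it is additive along chains of triangles.

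The twist $t_i$ is the signed distance between the feet of two chosen lifted seams, one on each side of a lift of $\gamma_i$. It increases under left twists. On one side, number the holes of the pair of pants so that hole $1$ is $\gamma_i$ and the chosen seam goes to hole $2$. Let $L_1,L_2,L_3\ge0$ be the lengths of the holes. The length $d_2\in(0,\infty]$ of the chosen seam satisfies
\[
\tanh^2\frac{d_2}2=\frac{\cosh\frac{L_3}2+\cosh\frac{L_1-L_2}2}{\cosh\frac{L_3}2+\cosh\frac{L_1+L_2}2}.
\]
Exchanging $2$ and $3$ gives the length $d_3$ of the seam from hole $1$ to hole $3$. Put
\[
\kappa_i=\log\bigl(e^{L_1/2}\tanh(d_3/2)-\tanh(d_2/2)\bigr),
\]
and let $\kappa_i'$ be the same quantity on the other side of $\gamma_i$.

\begin{lemma}\label{lem:shears}
The shears of $\lambda_X$ are determined by the following rules.
\begin{enumerate}
\item The shear along the spun seam joining holes $1$ and $2$ of a pair of pants is $(L_1+L_2-L_3)/2$, and similarly for the other two seams.
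\item The two triangles specified in the proof, on opposite sides of a lift of $\gamma_i$, have shear $t_i+\kappa_i+\kappa_i'$.
\item Reflection in a mirror changes the sign of shears. In particular, a triangle and its mirror image have shear $0$.
\end{enumerate}
Every difference of heights is a finite integer combination of the numbers $l_i/2$ and $t_i+\kappa_i+\kappa_i'$.
\end{lemma}

\begin{proof}
Lift $\gamma_i$ to $(0,\infty)$, with the pair of pants on the right and the foot of the chosen seam at $\ii y$. The spun seams that end at $\infty$ are the vertical lines over the points
\[
x_0=y\tanh(d_2/2),\qquad x_1=ye^{L_1/2}\tanh(d_3/2),\qquad x_{j+2}=e^{L_1}x_j .
\]
The triangle $(x_j,x_{j+1},\infty)$ has height $\log(x_{j+1}-x_j)$. So the shears of the two spun seams at hole $1$ add up to $L_1$. The same holds at the other holes, including cusps, and (1) follows.

The triangle $(x_0,x_1,\infty)$ has height $\log y+\kappa_i$. Applying $z\mapsto-1/z$ shows that its counterpart on the left has height $\log y'-\kappa_i'$, where $\log(y/y')=t_i$. This proves (2), and (3) is clear.

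The last assertion follows by additivity. Indeed, mirrors are locally finite in $\HH$, lifts of the $\gamma_i$ are locally finite in the universal cover of $S$, and spun seams are locally finite in the interior of each lifted pair of pants.
\end{proof}

Thus $A$, $B$, the levels and $n$ are explicit functions of the Fenchel-Nielsen coordinates.

A sequence $g_0,g_1,\dots$ of distinct lifts of curves of $\PP$ to the universal cover of $S$ is \emph{nested} if each $g_j$ separates $g_{j-1}$ from $g_{j+1}$. We say that $X$ and $Y$ are \emph{compatible} if, for every nested sequence, $\omega(g_0,g_j)$ is bounded either for both structures or for neither. The next proof shows that any two complete structures are compatible.

\begin{lemma}\label{lem:double}
If $X$ and $Y$ are not compatible, then $d_{qc}(X,Y)=\infty$. If they are compatible, then the markings induce a homeomorphism $h$ of $\partial\HH$ carrying $\lambda_X$ to $\lambda_Y$, and $2d_{qc}(X,Y)=\log K_\Gamma(h)$, where $\Gamma$ is the covering group of $X^d$.
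\end{lemma}

\begin{proof}
Realize the universal covers of $X$ and $Y$ as convex subsets of $\HH$. The markings give an order-preserving bijection between their vertices, which are dense in the two limit sets. A nested sequence either shrinks to a point or converges to a mirror. By \eqref{eq:ac} and \eqref{eq:ineq}, the second case occurs exactly when $\omega(g_0,g_j)$ is bounded. The mirrors obtained in this way are the lifts of the open boundary geodesics.

Compatibility therefore means that the bijection matches the gaps of the two limit sets. Equivalently, it extends to a homeomorphism between the limit sets. This holds if there is a quasiconformal map $X\to Y$, since the lift of such a map is a quasiconformal map between Jordan domains and so extends to their closures. The first assertion follows.

In the compatible case, repeated reflection in the mirrors gives an order-preserving bijection between dense subsets of $\partial\HH$, and hence the homeomorphism $h$. A quasiconformal map $X\to Y$ doubles to a $\Gamma$-equivariant extension of $h$ with the same dilatation.

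Conversely, suppose that $K_\Gamma(h)<\infty$. The extension in Theorem \ref{th:seppi} commutes with the reflections, so it induces a quasiconformal map $X\to Y$. Take an extremal map in its homotopy class. It satisfies the Hamilton--Krushkal condition for the integrable quadratic differentials that are real on the border. Its double thus satisfies this condition on $X^d$, and is extremal by the Reich--Strebel theorem. For both results, see \cite[Chapter 6]{Ga}.
\end{proof}

Let $\lambda$ be any triangulation and $h$ any homeomorphism of $\partial\HH$. Then $\lambda'=h(\lambda)$ is also a triangulation. We mark with a prime the objects attached to $\lambda'$, and we write $\Delta F=F'-F$. Put
\[
\delta_1=\sup_{g,\xi,\zeta}\bigl|\Delta\,\psi\bigl(\rho_g(\xi)-\rho_g(\zeta)\bigr)\bigr|,\qquad
\delta_2=\sup_{g,k}\bigl|\Delta\log\bigl(1+n(g,k)\bigr)\bigr|,
\]
and $\delta(\lambda,h)=\max(\delta_1,\delta_2)$.

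\begin{definition}\label{def:dP}
If $X$ and $Y$ are compatible, we set $d_\PP(X,Y)=\delta(\lambda_X,h)$, with $h$ as in Lemma \ref{lem:double}. Otherwise we set $d_\PP(X,Y)=\infty$.
\end{definition}

The map $h$ only serves to match the leaves. By Lemma \ref{lem:shears}, $d_\PP$ is computed from the coordinates alone. It is symmetric and satisfies the triangle inequality.

\section{Distortion of levels and of cross-ratios}\label{s:est}

We keep the notation $\lambda$, $h$, $\lambda'$. Using coordinates adapted to $g$ and $g'$, put
\[
D=\sup_g\ \sup_{x,y\in\mathbb{R}\setminus\{0\}}\bigl|\psi(\log|h(x)/h(y)|)-\psi(\log|x/y|)\bigr|,\qquad E=\sup_{g,\xi}|\Delta\eta_g(\xi)|.
\]
The quantities $D,E,\delta_1,\delta_2$ do not change when $\lambda$ and $\lambda'$ are exchanged. Lemma \ref{lem:level} gives $E\le2$. To compare small distances, we need to know that $E$ is small as well.

We use three elementary properties of $\psi$, in which $\varepsilon\le1/6$:
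\begin{enumerate}
\item[(a)] if $|\psi(u')-\psi(u)|\le\varepsilon$, then $|u'-u|\le3\varepsilon(1+|u|)$;
\item[(b)] if $0<x\le1$ and $|\psi(\log x')-\psi(\log x)|\le\varepsilon$, then $|x'-x|\le C\varepsilon$;
\item[(c)] if $|b|\le2$, then $|\psi(u'+b)-\psi(u+b)|\le3|\psi(u')-\psi(u)|$.
\end{enumerate}
Below, ``small'' means smaller than a suitable absolute constant.

\begin{lemma}\label{lem:forward}
If $D$ is small, then $E\le CD$ and $\delta_2\le CD$.
\end{lemma}

\begin{proof}
Let $\xi=(k,v)$ be an end seen from $g$. Reversing $g$ if necessary, we may assume that $v$ is the lower endpoint of $k$. Choose the origins so that $|v|=|v'|=1$. Then $\Pi$ and $\Pi'$ lie in $[0,1]^2$. By (b), corresponding leaves satisfy $|\Delta a|,|\Delta c|\le CD$. If we match the segments affinely, this holds along the whole of the two paths.

Let $\Pi_0$ be the initial part of $\Pi$ on which $ac\le0.9$. On it we have $a'c'\le0.95$. For bounded monotone continuous functions, integration by parts gives
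\[
\Bigl|\int F'\,dG'-\int F\,dG\Bigr|\le C\bigl(\sup|\Delta F|+\sup|\Delta G|\bigr),
\]
with a constant depending only on their bounds. Apply this first to the integrals defining $p$ and $s$, and then to $\int s^2da$ and $\int p^2dc$. We obtain $|\Delta A|,|\Delta B|\le CD$ on $\Pi_0$, where $A$ and $B$ are bounded.

If $\Pi_0\ne\Pi$, then $ac$ and $a'c'$ are at least $0.8$ at the end of $\Pi_0$. There $AB>1$ and $A'B'>1$, by \eqref{eq:ineq}. So in every case, and for both triangulations,
\[
A^*=\max_{\Pi_0}\frac{A}{\max(1,AB)},\qquad\min(1,\omega)=\max_{\Pi_0}\min(1,AB).
\]
Both quantities therefore change by at most $CD$. Since $\eta_g(\xi)=-\log A^*\in[-1,1]$, we get $E\le CD$.

The estimate $|\Delta\min(1,\omega)|\le CD$ holds for all pairs of leaves, because $\omega=\omega'=0$ for leaves with a common endpoint. By Lemma \ref{lem:n}(2), $|\Delta n|\le CD\,(2\max(n,n')+1)$. Hence $\delta_2\le CD$.
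\end{proof}

The converse estimate is less direct, since a level only sees the beginning of a chain. We prove it by a contraction argument.

\begin{lemma}\label{lem:backward}
If $\delta_1$ is small, then $E\le C\delta_1$.
\end{lemma}

\begin{proof}
Fix $g$. We call a leaf $m$ \emph{thin} if $\omega(g,m)\le1$ and $\omega'(g,m)\le1$.

\smallskip
\noindent\emph{Step 1.} Let $m$ be thin, with $B(g,m)>0$. Choose the origins of $g$ and $g'$ so that $B(g,m)=B'(g,m)=1$, and transport them to $m$ and $m'$. The upper end of $m$ seen from $g$ has level $0$ in both triangulations. So does the upper end of $g$ seen from $m$. By (a), all ends satisfy
\begin{equation}\label{eq:slow}
|\Delta\rho_g(\xi)|\le3\delta_1(1+|\rho_g(\xi)|),\qquad|\Delta\rho_m(\xi)|\le3\delta_1(1+|\rho_m(\xi)|).
\end{equation}
At every leaf of $[g,m]$ we have $A,B\le1$. Each of the numbers $\log A$ and $-\log B$ is either a level in both triangulations or infinite in both. So (b) gives $|\Delta A|,|\Delta B|\le C\delta_1$. If we match the segments affinely in the variables $(A,B)$, then $\|\Delta W\|\le C\delta_1$ along $\Pi(g,m)$.

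By \eqref{eq:ode}, $d(M'M^{-1})=M'\,d(\Delta W)\,M^{-1}$. The entries of $M$ and $M'$ are monotone and at most $e$. Integrating by parts, we find that at $m$
\begin{equation}\label{eq:DM}
\|\Delta M\|\le C\delta_1.
\end{equation}

\smallskip
\noindent\emph{Step 2.} Let $\xi=(k,v)$ with $k$ thin. We may assume that $v$ is the upper endpoint, and we apply Step 1 with $m=k$. Both levels vanish, and $|v|=p/r$ with $p,r\ge1$. By \eqref{eq:DM}, $|\Delta\eta_g(\xi)|\le C\delta_1$.

\smallskip
\noindent\emph{Step 3.} Suppose that $k$ is not thin, and let $m$ be the last thin leaf of $[g,k]$. Either $m$ has a successor, which is not thin, or else $\omega(g,m)=1$ or $\omega'(g,m)=1$. Exchange $\lambda$ with $\lambda'$ and reverse $g$ if necessary. We may then assume that
\[
(A+\alpha)B\ge1,
\]
where $A$ and $B$ are evaluated at $m$, and $\alpha$ is either $0$ or the term $e^{\sigma(T)}$ of a triangle $T$ that follows $m$ and points up. Normalize as in Step 1. Then $B^*(g,k)=1$ and $\rho_g(\xi)=0$. By \eqref{eq:slow}, $|\rho_g'(\xi)|\le3\delta_1$.

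It remains to estimate $\Delta\log|v|$. Write $|v|=M(x)$ and $|v'|=M'(x')$, where the matrices are evaluated at $m$. Since $x\ge\alpha$, we have $A\ge1/2$ or $x\ge1/2$.

If $v$ is an endpoint of $m$, then $x'=x\in\{0,\infty\}$. Otherwise put $u=\log x$ and $u'=\log x'$. As $u=\rho_m(\xi)+\eta_m(\xi)$, \eqref{eq:slow} gives
\[
|u'-u|\le E+3\delta_1(2+|u|)\le3+|u|/2 .
\]
Every $w$ between $u$ and $u'$ thus satisfies $|w|\ge|u|/2-3$. It also satisfies $w\ge-5$, unless $A\ge1/2$. In both cases $Ae^{-w}+e^w\ge e^{|w|-10}$. Consequently
\[
\frac{d}{dw}\log M(e^w)=\frac1{(p+qe^{-w})(s+re^w)}\le\frac1{1+Ae^{-w}+e^w}\le\frac1{1+e^{|u|/2-13}} .
\]
With $\theta=1/(1+e^{-13})<1$, we obtain
\[
|\log M(x')-\log M(x)|\le\theta E+C\delta_1.
\]
This inequality is trivial when $x'=x$.

In all cases we have $A\ge1/2$ or $x'\ge e^{-5}$. So the numerator and the denominator of $M(x')=(px'+q)/(rx'+s)$ are both at least $(1+x')/C$. By \eqref{eq:DM}, $|\log M'(x')-\log M(x')|\le C\delta_1$, and this remains true for $x'=\infty$. Altogether, $|\Delta\eta_g(\xi)|\le\theta E+C\delta_1$.

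\smallskip
Taking the supremum in Steps 2 and 3 gives $E\le\theta E+C\delta_1$. Since $E$ is finite, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:D}
We have $C^{-1}D\le\delta_1\le CD$.
\end{proposition}

\begin{proof}
The two lemmas and the bound $E\le2$ give $E\le C\min(D,\delta_1)$, with no smallness assumption. Since the vertices are dense, $D$ can be computed using vertices only. For two ends $\xi=(k,v)$ and $\zeta=(m,w)$,
\[
\log|v/w|=\bigl(\rho_g(\xi)-\rho_g(\zeta)\bigr)+\bigl(\eta_g(\xi)-\eta_g(\zeta)\bigr).
\]
By (c), $D\le3\delta_1+2E$ and $\delta_1\le3D+2E$.
\end{proof}

The quantity $D$ only involves quadruples that contain a leaf. We now pass to arbitrary ideal squares.

\begin{proposition}\label{prop:cr}
We have $\log(1+\|h\|_{cr})\le C\delta$, where $\delta=\delta(\lambda,h)$.
\end{proposition}

\begin{proof}
Suppose first that $\delta$, and hence $D$, is small. Given an ideal square, choose a leaf $g$ with an origin within distance $1$ of its centre. Normalize $h$ so that it fixes $0,1,\infty$. By (b), $h$ moves every point by at most $CD$ in the visual metric seen from $\ii$. The vertices of the square are uniformly separated in this metric. So the cross-ratio changes by at most $CD\le C\delta$.

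For the other finite values of $\delta$, it suffices to prove that $\|h\|_{cr}\le Q$. Here and below, $Q$ stands for any bound of the form $Ce^{C\delta}$. We write $z\approx w$ when $\dist(z,w)\le Q$.

Orient all the leaves. Define a bijection $F:\lambda\to\lambda'$ by $F(\pi_gx)=\pi_{g'}h(x)$, for ideal points $x$ on the right of the leaf $g$. By the definition of $D$, for $z\in g$ and for an ideal point $x$ on either side of $g$,
\begin{equation}\label{eq:F}
\dist\bigl(\pi_{g'}h(x),Fz\bigr)\le Q\bigl(1+\dist(\pi_gx,z)\bigr).
\end{equation}

We claim that $Fz\approx Fw$ whenever $z\in g$, $w\in k$ and $\dist(z,w)\le3$. For $g=k$ this follows from \eqref{eq:F}. Otherwise $n(g,k)\le3$, so $n'(g,k)\le4e^{\delta}$. By Lemma \ref{lem:n}(3), there is a subdivision of $[g,k]$ into at most $Q$ pieces with $\omega'\le1$. All its leaves meet the segment $[z,w]$. It is therefore enough to treat the case $\omega'(g,k)\le1$, in which $\dist(g',k')\le3$ by \eqref{eq:ac} and \eqref{eq:ineq}.

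Let $x$ be the ideal point beyond $k$ with $\pi_kx=w$. Let $y$ be the ideal point beyond $g$ with $\pi_gy=z$. By Lemma \ref{lem:proj}, $\dist(\pi_gx,z)\le5$ and $\dist(\pi_ky,w)\le5$. So \eqref{eq:F} gives
\[
Fz\approx\pi_{g'}h(x),\qquad\pi_{k'}h(x)\approx Fw\approx\pi_{k'}h(y).
\]
Now apply Lemma \ref{lem:proj} to $g'$ and $k'$. Its first inequality gives
\[
Fz\approx\pi_{g'}\pi_{k'}h(x)\approx\pi_{g'}Fw .
\]
Its second inequality shows that $\pi_{k'}h(y)$ is within distance $C$ of $g'$, so that $Fw\approx\pi_{g'}Fw$. This proves the claim.

The same claim holds for $F^{-1}$, and both laminations are $1$-dense. Hence $F$ extends to a quasi-isometry of $\HH$ whose two constants are at most $Q$. Its boundary map agrees with $h$ at the vertices, and so equals $h$.

The constant in the Morse lemma is polynomial in the quasi-isometry constants \cite{GS}. The four sides of an ideal square pass within distance $1$ of its centre $o$. So the four sides of the image quadrilateral pass within distance $Q$ of $Fo$. The two pairs of opposite sides of that quadrilateral are at distances $d$ and $\tilde d$, where $\sinh^2(d/2)=|\mathrm{cr}|$ and $\sinh^2(\tilde d/2)=1/|\mathrm{cr}|$. As $d,\tilde d\le Q$, we get $\bigl|\log|\mathrm{cr}|\bigr|\le Q$.
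\end{proof}

\section{Comparison with the quasiconformal distance}\label{s:main}

\begin{theorem}\label{th:general}
Let $\lambda$ be a triangulation of $\HH$. Let $h$ be a homeomorphism of $\partial\HH$ that conjugates a Fuchsian group $\Gamma$, possibly trivial, to a Fuchsian group. Then
\[
C^{-1}\delta(\lambda,h)\le\log K_\Gamma(h)\le C\,\delta(\lambda,h).
\]
\end{theorem}

\begin{proof}
Suppose that $h$ has a $K$-quasiconformal extension. By scaling its Beltrami coefficient, factor this extension into $N$ maps of dilatation $K^{1/N}$. Each factor has $D\le C(\log K)/N$ with respect to any triangulation, by Lemma \ref{lem:teich}. For large $N$, Lemma \ref{lem:forward} and Proposition \ref{prop:D} show that each factor has $\delta\le C(\log K)/N$. The triangle inequality gives $\delta(\lambda,h)\le C\log K$.

Conversely, apply Proposition \ref{prop:cr} to $(\lambda,h)$ and to $(\lambda',h^{-1})$. We get $\log(1+R)\le C\delta(\lambda,h)$, where $R=\max(\|h\|_{cr},\|h^{-1}\|_{cr})$. Proposition \ref{prop:ext} concludes the proof.
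\end{proof}

Combining this with Lemma \ref{lem:double} and Definition \ref{def:dP}, we obtain the main result.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that for every surface $S$, every pair of pants decomposition $\PP$ and all hyperbolic structures $X$ and $Y$,
\[
C^{-1}d_\PP(X,Y)\le d_{qc}(X,Y)\le C\,d_\PP(X,Y).
\]
In particular, $X\in\TT_{qc}(H_0)$ if and only if $d_\PP(H_0,X)<\infty$.
\end{theorem}

To decide whether a structure lies in $\TT_{qc}(H_0)$, the levels are enough.

\begin{corollary}
Two structures are quasiconformally equivalent if and only if they are compatible and $\delta_1<\infty$.
\end{corollary}

\begin{proof}
Only sufficiency remains to be proved. If $\delta_1<\infty$, then $D<\infty$. By \eqref{eq:ac} and \eqref{eq:ineq}, there is then an $\varepsilon>0$ such that $\dist(g,k)\le\varepsilon$ implies $\omega'(g,k)\le1$. If $\dist(g,k)\le3$, the construction in Lemma \ref{lem:n}(3) subdivides $[g,k]$ into at most $6/\varepsilon+1$ pieces bounded by leaves at distance at most $\varepsilon$. This replaces the only use of $\delta_2$ in the proof of Proposition \ref{prop:cr}. Hence $\|h\|_{cr}<\infty$, and Theorem \ref{th:seppi} and Lemma \ref{lem:double} apply.
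\end{proof}

\section{The upper-bound condition is necessary}\label{s:upper}

In this section $S$ has no boundary. We first show that a long curve of $\PP$ is always accompanied by many nearby lifts of curves of $\PP$.

\begin{lemma}\label{lem:bunch}
For every $N$ there is an $L$ with the following property. If some curve of $\PP$ has length at least $L$, then some geodesic arc of length at most $1$ crosses the curves of $\PP$ at least $N$ times.
\end{lemma}

\begin{proof}
Call the projection of one geodesic to a disjoint one its \emph{shadow}. For geodesics at distance $d$, the shadow has length $2\log\coth(d/2)$.

Let $g=(0,\infty)$ be a lift of a curve of length $l$, and consider the lifted pair of pants on its right. The lifted seams issuing from $g$ end on lifted boundary curves $(x_j,y_j)$. Here $x_j\le y_j<x_{j+1}$, with equality for a cusp, and $x_{j+2}=e^lx_j$. A lifted seam joins $(x_j,y_j)$ to $(x_{j+1},y_{j+1})$. The geodesic containing it has endpoints $u\in[x_j,y_j]$ and $v\in[x_{j+1},y_{j+1}]$. Reflection in this geodesic preserves the lifted pair of pants. It carries $g$ to a lifted boundary curve with endpoints
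\[
\frac{2uv}{u+v}\le2y_j\qquad\text{and}\qquad\frac{u+v}2\ge\frac{x_{j+1}}2 .
\]
Thus $g$ is divided into intervals, four in each period. Each of them, once shortened by $\log2$ at both ends, lies in the shadow of a lifted curve on the right. A segment $I\subset g$ of length at most $l$ is covered by five of these intervals. So one such shadow overlaps $I$ in length at least $|I|/5-2$.

Let $g_0$ be a lift of the long curve. We construct nested lifts $g_1,g_2,\dots$, and we let $\ell_j$ be the length of the shadow of $g_0$ on $g_j$. The previous paragraph provides $g_1$ with $\ell_1\ge L/5-2$.

Suppose that $g_j$ has been constructed. The translates of $g_0$ under the stabilizer of $g_j$ are disjoint, so $\ell_j$ is at most the period of $g_j$. Hence there is a lift $g_{j+1}$ on the other side of $g_j$ whose shadow overlaps that of $g_0$ in length $2b\ge\ell_j/5-2$. If $b\ge1$, then by \eqref{eq:sinh} both $g_0$ and $g_{j+1}$ pass within $Ce^{-b}$ of the midpoint of the overlap. Therefore $\ell_{j+1}\ge\ell_j/5-C$.

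For $L$ large enough, we reach a lift $g_N$ with $\dist(g_0,g_N)<1$.
\end{proof}

\begin{theorem}\label{th:converse}
Suppose that $S$ has no boundary and that $H_0$ is complete. The following are equivalent:
\begin{enumerate}
\item $H_0$ is upper-bounded;
\item $\TT_{qc}(H_0)=\TT_{FN}(H_0)$;
\item adding $1$ to every twist of $H_0$ gives a point of $\TT_{qc}(H_0)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication $(1)\Rightarrow(2)$ is \cite[Theorem 8.10]{ALPSS}, and $(2)\Rightarrow(3)$ is clear. Assume (3). By Lemma \ref{lem:double}, the twisted structure is compatible with $H_0$, and hence complete. The twist therefore lifts to a left earthquake of $\HH$ with quasisymmetric boundary map. Its measure gives weight $1$ to every lift of a curve of $\PP$. By Theorem \ref{th:quake}, this measure has finite norm. By Lemma \ref{lem:bunch}, the lengths are bounded.
\end{proof}

\section{Examples}\label{s:ex}

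We first compute the sums $A$ and $B$ in the most common situation.

\begin{example}
Let $g_0,\dots,g_N$ be nested lifts of curves of $\PP$, running from left to right. Suppose that $g_{j-1}$ and $g_j$ are joined by a lifted seam of length $d_j$. Let $b_j$ be the signed distance along $g_j$ from the foot of the $j$-th seam to the foot of the next one. It equals the twist of the curve covered by $g_j$, up to a multiple of half its length.

Between $g_{j-1}$ and $g_j$ lies a fan of triangles pointing up, followed by a fan pointing down. Summing over each fan gives
\[
A(g_0,g_N)=\sum_{j=1}^Ne^{y_j}\tanh\frac{d_j}2,\qquad B(g_0,g_N)=\frac12\sum_{j=1}^Ne^{-y_j}\sinh d_j .
\]
Here $y_j$ is the height of the foot of the $j$-th seam on $g_{j-1}$, and
\[
y_{j+1}=y_j+b_j-2\log\cosh(d_j/2).
\]
When $\sum d_j\le1$, the two sums are thus comparable to $\sum_jd_je^{\pm(y_1+b_1+\dots+b_{j-1})}$.
\end{example}

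The next application shows that twists along nearby curves can cancel each other.

\begin{proposition}\label{prop:cancel}
Suppose that $S$ has no boundary and that $X$ is complete. Let $Y$ be obtained from $X$ by adding $\tau_i$ to each twist $t_i$. Assume that, along every transverse geodesic arc of length at most $1$ in $X$, the sum of the $\tau_i$ over all crossings has absolute value at most $L$. Then $d_{qc}(X,Y)\le CL$.
\end{proposition}

\begin{proof}
Fix leaves $g$ and $k$. For suitable origins, the height of a triangle changes by plus or minus the sum of the $\tau_i$ over the lifted curves that separate it from $g$. The triangles that contribute to $(A^*,B^*)$ in $X$ are within distance $3$ of $g$. Their heights therefore change by at most $CL$.

Consequently, $A$ and $B$ change by factors at most $e^{CL}$ up to the stopping point in $X$. By \eqref{eq:max} and the monotonicity of $A$ and $B$, so do $A^*$, $B^*$ and $\min(1,\omega)$. Hence $n$ also changes by a factor at most $e^{CL}$.

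Along any nested sequence, $n(g_0,g_j)$ tends to infinity in $X$, because the sequence shrinks to a point. It therefore tends to infinity in $Y$. By Lemma \ref{lem:n}(1), $Y$ is complete, so the two structures are compatible. We have shown that $d_\PP(X,Y)\le CL$, and Theorem \ref{th:main} applies.
\end{proof}

\begin{example}\label{ex:signs}
Let $H_0$ be a flute surface with curves $\gamma_1,\gamma_2,\dots$ of lengths $l_j=1+\log j$, all other holes being cusps. The collar of $\gamma_j$ has width comparable to $j^{-1/2}$, so $H_0$ is complete. By Theorem \ref{th:converse}, adding $1$ to every twist leads out of $\TT_{qc}(H_0)$.

Now add $(-1)^j$ to $t_j$ instead. An essential arc in a pair of pants that joins a boundary curve to itself must cross the opposite seam. Since $|l_{j+1}-l_j|\le1$, the hexagon formula \cite[Lemma 2.1]{ALPSS} bounds the length of such an arc below by an absolute constant. The indices of the curves crossed by a geodesic arc of length $1$ therefore form a bounded number of runs of consecutive integers. The signs $(-1)^j$ have sum at most $1$ in absolute value over each run. By Proposition \ref{prop:cancel}, the new structure lies in $\TT_{qc}(H_0)$.

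The two deformations change each coordinate by the same amount in absolute value, and only one of them is quasiconformal.
\end{example}

\end{document}
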